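\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[a4paper, total={6in, 8.6in}]{geometry}
\usepackage[linktocpage]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\bfA}{\mathbf{A}}
\newcommand{\bfD}{\mathbf{D}}
\newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\bfi}{\mathbf{i}}
\newcommand{\bfj}{\mathbf{j}}
\newcommand{\pol}{\mathrm{pol}}
\newcommand{\uf}{\mathrm{uf}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\tr}{\mathrm{tr}}
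\newcommand{\ve}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\arabic*)}}

\begin{document}

\title{On the universal polynomials in the cluster realization of quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we determine all universally polynomial elements of the quantum cluster algebra of $G$-local systems on a punctured disk with two special points, in every Lie type. With at least two punctures, they form exactly the quantum group with its Cartan generators not inverted, which is a converse to the polynomiality theorem of Ip and Ye. With one puncture, they form a free module of rank $|W|$ over it. We deduce the Goncharov--Shen conjecture identifying the quantum group with the Weyl group invariants of the cluster algebra, previously proved in the simply laced case.
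\end{abstract}

\tableofcontents

\section{Introduction}

Let $\fg$ be a complex semisimple Lie algebra with adjoint group $G$ and Weyl group $W$. The Drinfeld double $\fD_q(\fg)$, with generators $E_i,F_i,K_i^{\pm1},K_i'^{\pm1}$, was embedded into a quantum cluster torus by Schrader--Shapiro in type $A$ \cite{SS19} and by Ip in general \cite{Ip18}. Goncharov--Shen \cite{GS19} explained this embedding through the moduli spaces $\sP_{G,\bS}$ of $G$-local systems on decorated surfaces. For the disk $\odot_n$ with $n\geq1$ punctures and two special boundary points, they obtained a homomorphism $\kappa_n$ from $\fD_q(\fg)$ to the algebra $\cO_q(\sP_{G,\odot_n})$ of elements that are Laurent in every cluster. Here $\kappa_1$ is the standard realization, and $\kappa_n$ comes from it by the iterated coproduct.

Ip and Ye \cite{IY25} proved that $\kappa_n$ sends $E_i,F_i,K_i,K_i'$ to \emph{universal polynomials}, that is, to elements with no negative exponent in any cluster. They asked for a description of the whole subalgebra $\cO_q^\pol\subset\cO_q$ of universal polynomials. Their criterion for membership involves the $g$-vectors of all seeds, of which there are infinitely many in general, and they worked it out for $\mathfrak{sl}_2$ and $n=1$.

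A related question concerns the image of $\kappa_1$. Goncharov and Shen conjectured that $\kappa_1$ identifies $\cU_q(\fg)$ with $\cO_q(\sP_{G,\odot_1})^W$ modulo the outer monodromy. Shen proved the classical limit of this statement in all types \cite{She20}, and the conjecture itself in types $ADE$ \cite{She22}. In type $A$, Ip and Tan have recently made the inverse map explicit \cite{IT26}. To our knowledge the non-simply laced case has remained open.

We answer both questions. Let $\bfD\subset\fD_q(\fg)$ be the integral form of Section \ref{sec:qg}, and let $\bfD^\pol$ be its part with no negative powers of $K_i,K_i'$. Over the field of fractions, $\bfD^\pol$ is the algebra generated by $E_i,F_i,K_i,K_i'$.

\begin{mainthm}[Theorem \ref{main} and Corollary \ref{cor:qg}]
Let $\fg$ be of any type.
\begin{enumerate}
\item For $n\geq2$, the map $\kappa_n$ is an isomorphism
\[
\bfD^\pol\simeq\cO_q^\pol(\sP_{G,\odot_n}).
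\]
\item The map $\kappa_1$ gives isomorphisms
\[
\bfD^\pol\simeq\cO_q^\pol(\sP_{G,\odot_1})^W,\qquad \bfD\simeq\cO_q(\sP_{G,\odot_1})^W.
\]
Moreover $\cO_q^\pol(\sP_{G,\odot_1})$ and $\cO_q(\sP_{G,\odot_1})$ are free of rank $|W|$ over $\bfD^\pol$ and $\bfD$ respectively, with a common explicit basis of monomials.
\end{enumerate}
In particular, the Goncharov--Shen conjecture holds in all types.
\end{mainthm}

Thus for $n\geq2$ the quantum group is recovered from the cluster structure alone, without taking invariants. Theorem \ref{main} is more general. It applies to all once-punctured disks and all bordered surfaces with at least two punctures, provided that each boundary circle has at least two special points. In the simply laced case, we also extend the positivity statement of \cite{IY25} from the generators to a basis (Corollary \ref{cor:pos}).

The idea of the proof is that polynomiality in one seed bounds the degrees from above in another. With two punctures, this bound forces a classical universal polynomial to depend only on the boundary data and on points of the flag variety. The latter dependence is trivial because the flag variety is projective. With one puncture, the universal polynomials form an integral closure, which we compute using the toric part of Vinberg's semigroup \cite{Vin95}. In both cases the answer has finite dimensional graded pieces, so it can be lifted from $q=1$. The Main Theorem uses no quantum positivity, and for this reason all types can be treated at once.

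Several of the tools are familiar. Reddening sequences are used to compare lowest and highest terms in \cite{Qin19}, leading terms are used to prove injectivity in \cite{SS19}, and gradings are used to control specialization in \cite{GLS20}. The relevance of the Grothendieck--Springer resolution was recognized in \cite{SS15,She20}.

Section \ref{sec:prelim} collects the facts we need on cluster algebras. Section \ref{sec:repn} describes the integral forms and states the results quoted from \cite{GS19,She20,IY25}. Section \ref{sec:poly} contains the proofs, and Section \ref{sec:disc} lists the cases that we do not treat.

\section{Preliminaries on cluster algebras}\label{sec:prelim}

\subsection{Basic definitions and properties}

We use the quantum cluster $\mathcal X$-varieties of \cite{FG09} with the conventions of \cite{IY25}. A seed $\Sigma$ has a finite vertex set $V=V_\uf\sqcup V_\fr$ of mutable and frozen vertices, and multipliers $d_j$ dividing a fixed integer $d$. It carries a $\frac1{2d}\Z$-valued skew-symmetric form on $\Z^V=\bigoplus_j\Z e_j$, and $\ve_{kj}:=d_k\{e_k,e_j\}$ is an integer unless $k$ and $j$ are both frozen. Put
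\[
v:=q^{1/2d},\qquad \bL:=\Z[v^{\pm1}],\qquad \bK:=\Q(v).
\]
The quantum torus $\T_\Sigma$ has the $\bL$-basis of \emph{monomials} $X^n$, $n\in\Z^V$, with $X^{n+m}=q^{\{n,m\}}X^nX^m$. The cluster variables are $X_j:=X^{e_j}$. A monomial $X^n$ is \emph{standard} if $\{e_k,n\}\geq0$ for all $k\in V_\uf$.

The mutation at $k\in V_\uf$ is the change of basis $e_k'=-e_k$, $e_j'=e_j+[\ve_{kj}]_+e_k$ for $j\neq k$, followed by conjugation with the quantum dilogarithm of $X_k$. It has the form
\begin{equation}\label{qmut}
(X')^n=X^{n'}\varphi_n(X_k),\qquad n'=\sum_j n_je_j',
\end{equation}
where $\varphi_n$ or its inverse is a product of $|d_k\{e_k,n'\}|$ factors $1+v^aX_k$ with $a\in\Z$. At $v=1$,
\begin{equation}\label{cmut}
X_k'=X_k^{-1},\qquad X_j'=X_jX_k^{[\ve_{kj}]_+}(1+X_k)^{-\ve_{kj}}\quad(j\neq k).
\end{equation}

\begin{defn}
The algebra $\cO_q$ is the intersection of the $\T_\Sigma$ over a mutation class. The subalgebra $\cO_q^\pol$ consists of the elements whose exponents lie in $\N^V$ in every seed. The classical algebras $\cO^\pol\subset\cO$ are defined in the same way over $\C$, using \eqref{cmut}.
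\end{defn}

We call an $\bL$-submodule $M\subset\T_\Sigma$ \emph{saturated} if $M=\bK M\cap\T_\Sigma$.

\begin{lem}\label{basic}
\begin{enumerate}
\item The mutation at $k$ preserves the grading by the exponent of $X_j$ for every $j\neq k$. Hence the four algebras above are graded by the exponents of the frozen variables.
\item $\cO_q$ and $\cO_q^\pol$ are saturated in every $\T_\Sigma$. Setting $v=1$ gives a homomorphism $\cO_q\to\cO$, $f\mapsto\ov f$, which is independent of the seed and sends $\cO_q^\pol$ into $\cO^\pol$.
\item A unit of $\cO$ is a scalar multiple of some $X^n$ with $\{e_k,n\}=0$ for all $k\in V_\uf$. The quantum monomial $X^n$ is then a monomial in every seed, with the same exponent as its classical limit.
\end{enumerate}
\end{lem}

\begin{proof}
In \eqref{qmut}, the vectors $n$ and $n'$ differ only in the $k$-th coordinate, which gives (1). The factor $\varphi_n$ expands in $\bL[[X_k]]$. Hence the coefficients of an element of $\bK\cO_q$ in one seed are $\bL$-linear combinations of its coefficients in an adjacent seed, compatibly with $v=1$. This gives (2). A unit of $\cO$ is a multiple of a monomial in each seed, so the factors $\varphi_n$ that occur for it are trivial. This gives (3).
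\end{proof}

The \emph{frozen degree} of a monomial is the sum of its frozen exponents.

\subsection{Reddening sequences}

A mutation sequence from $\Sigma'$ to $\Sigma$ is \emph{reddening} if the $c$-vectors of the mutable vertices of $\Sigma$ relative to $\Sigma'$ are the vectors $-e_j$, $j\in V_\uf$, in some order. We relabel the mutable vertices accordingly. By the separation formula \cite[Proposition 3.13]{FZ07}, and because $F$-polynomials have constant term $1$ \cite{GHKK18}, the classical variables satisfy
\begin{equation}\label{red}
X_j=(X_j')^{-1}\eta_j\quad(j\in V_\uf),\qquad X_b=X_b'\,(X')^{c_b}\eta_b\quad(b\in V_\fr).
\end{equation}
Here $c_b\in\Z^{V_\uf}$, and each $\eta$ is a power series in the mutable variables of $\Sigma'$ with constant term $1$.

\subsection{Specialization}

For $M\subset\T_\Sigma$, write $\ov M$ for the complex span of its specialization at $v=1$.

\begin{lem}\label{lift}
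Let $M'\subset M$ be saturated submodules of $\T_\Sigma$, graded by the frozen degree. If the graded pieces of $M'$ have finite rank and $\ov M\subset\ov{M'}$, then $M=M'$.
\end{lem}

\begin{proof}
We work in one degree. Elements with linearly independent specializations are linearly independent, so $\dim\ov{M'}\leq\dim\bK M'$.

Let $L\subset\bK M$ be a subspace of finite dimension $m$. Its elements with coefficients in the discrete valuation ring $\Q[v]_{(v-1)}$ form a direct summand of the free module on the finitely many monomials involved. A basis of this summand therefore stays independent at $v=1$. After multiplying by a common denominator that does not vanish at $v=1$, this basis lies in $\bK M\cap\T_\Sigma=M$. Thus $m\leq\dim\ov M\leq\dim\bK M'$. It follows that $\bK M=\bK M'$, and saturation gives $M=M'$.
\end{proof}

\section{Quantum groups and their cluster realizations}\label{sec:repn}

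\subsection{Root systems}

Let $\alpha_i$ and $\omega_i$, $i\in I=\{1,\dots,r\}$, be the simple roots and fundamental weights. Let $Q\subset P$ be the root and weight lattices, and $Q_+:=\sum_i\N\alpha_i$. We normalize $(\alpha_i,\alpha_i)=2/d_i$, with $d_i=1$ for long roots, and put $q_i:=q^{1/d_i}$ and $d:=\mathrm{lcm}(d_i)$. For $\mu\in P$, let $\mu^+$ be the dominant weight in $W\mu$, and let $\mu^*:=-w_0\mu$, so that $\alpha_i^*=\alpha_{i^*}$. We fix a reduced word $\bfi$ of the longest element $w_0$, of length $N$.

Let $B=UH$ and $B^-$ be opposite Borel subgroups of $G$. Let $x_i(t)\in U$ be the simple root subgroups, and let $\ov w_0$ be the standard lift of $w_0$.

\subsection{The double $\fD_q(\fg)$ and its integral forms}\label{sec:qg}

The $\bK$-algebra $\fD_q(\fg)$ is generated by $E_i,F_i$ and commuting invertible elements $K_i,K_i'$. The $E_i$, and likewise the $F_i$, satisfy the quantum Serre relations. Conjugation by $K_i$ or by $K_i'^{-1}$ multiplies $E_j$ by $q^{(\alpha_i,\alpha_j)}$ and $F_j$ by $q^{-(\alpha_i,\alpha_j)}$, and
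\[
[E_i,F_j]=\delta_{ij}(q_i-q_i^{-1})(K_i'-K_i).
\]
The quantum group $\cU_q(\fg)$ is the quotient by the relations $K_iK_i'=1$.

Let $\cU^+$ be the subalgebra generated by the $E_i$, and let $\cU^+_\bL$ be the $\bL$-algebra generated by the divided powers $E_i^{(a)}$. Following \cite[Chapter 1]{Lus93}, equip $\cU^+\otimes\cU^+$ with the product twisted by $q^{(\cdot,\cdot)}$, and let $\Delta_+$ be the algebra map $E_i\mapsto E_i\otimes1+1\otimes E_i$. There is a nondegenerate symmetric form on $\cU^+$ with $(1,1)=1$, $(E_i,E_j)=\delta_{ij}$ and $(x,yy')=(\Delta_+x,y\otimes y')$.

\begin{defn}
Put $\bfA:=\{x\in\cU^+:(x,\cU_\bL^+)\subset\bL\}$, and let $\bfA^-$ be its image under $E_i\mapsto F_i$. We define the $\bL$-submodules
\[
\bfD^\pol:=\bfA\cdot\bfA^-\cdot\bL[K_i,K_i']_{i\in I},\qquad \bfD:=\bfA\cdot\bfA^-\cdot\bL[K_i^{\pm1},K_i'^{\pm1}]_{i\in I}.
\]
\end{defn}

Theorem \ref{main} will show in particular that these are subalgebras. The specialization of $\cU_\bL^+$ at $v=1$ over $\C$ is the enveloping algebra of $\mathrm{Lie}\,U$. Hence that of $\bfA$ is its graded dual $\C[U]$.

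For a word $\bfj=(j_1,\dots,j_M)$ and $a\in\N^M$, put $E_\bfj^{(a)}:=E_{j_1}^{(a_1)}\cdots E_{j_M}^{(a_M)}$. Let $t_1,\dots,t_M$ satisfy
\begin{equation}\label{tcomm}
t_lt_k=q^{(\alpha_{j_k},\alpha_{j_l})}t_kt_l\qquad(k<l).
\end{equation}
Feigin's homomorphism $\Phi_\bfj:E_i\mapsto\sum_{j_l=i}t_l$ is the iterate of $\Delta_+$ followed by the projections to $\bK[E_{j_l}]$; see \cite{Ber96}. Since $(E_i^a,E_i^{(a)})=q_i^{a(a-1)/2}$, it is given by
\begin{equation}\label{feigin}
\Phi_\bfj(x)=\sum_{a\in\N^M}\Big(\prod_l q_{j_l}^{-a_l(a_l-1)/2}\Big)\,(x,E_\bfj^{(a)})\;t_1^{a_1}\cdots t_M^{a_M}.
\end{equation}
For $x\in\bfA$ the coefficients lie in $\bL$. At $v=1$, the sum is the value of $\ov x\in\C[U]$ at $x_{j_1}(t_1)\cdots x_{j_M}(t_M)$.

There is a subset $\cS\subset\N^N$, the string cone, such that the $E_\bfi^{(a)}$ with $a\in\cS$ form an $\bL$-basis of $\cU_\bL^+$. Indeed, they are unitriangular with respect to the canonical basis \cite{Kas93}, \cite[Section 10]{Lit98}. Let $\{\xi_a\}_{a\in\cS}$ be the dual basis of $\bfA$. Then \eqref{feigin} gives
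\begin{equation}\label{string}
\Phi_\bfi(\xi_a)\in v^\Z\,t^a+\sum_{a'\notin\cS}\bL\,t^{a'}.
\end{equation}

\subsection{Cluster realizations}\label{sec:real}

Throughout, $\bS$ is a connected oriented surface with at least one puncture and non-empty boundary. We assume that each boundary circle has at least two special points, and we write $S$ for the set of special points.

The smooth irreducible variety $\sP=\sP_{G,\bS}$ parametrizes $G$-local systems with an invariant flag at each puncture, a flag at each special point, and a pinning on each boundary interval. The pinning $\mathsf p_s$ on the interval preceding $s\in S$ is a trivialization in which the flag at $s$ is $B$ and the flag at the other end is $B^-$. If $s^+$ is the special point after $s$, parallel transport along the boundary gives
\[
\mathsf p_{s^+}=\mathsf p_s\,\gamma_s\ov w_0,\qquad\gamma_s=u_sh_s\in B,\quad u_s\in U,\ h_s\in H.
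\]
The data on a collar of a boundary circle $C$ are classified by the tuple $(\gamma_s)_{s\in C}$, which is arbitrary. The monodromy along $C$ is the ordered product of the $\gamma_s\ov w_0$.

\subsubsection{Seeds}

We recall the construction of \cite{GS19}; see also \cite[Section 3]{She20} and \cite[Section 4]{IO20}. Take an ideal triangulation without self-folded triangles, and decorate each triangle with one of its corners and the word $\bfi$. Amalgamation of the seeds of the triangles gives a seed with $r$ vertices on each edge and $N-r$ vertices inside each triangle. The frozen vertices are those on the boundary.

The variables of this seed freely generate $\C(\sP)$. A variable inside a triangle depends only on the flags of that triangle. A variable on an edge depends only on the flags of the adjacent triangles and, for a boundary edge, on its pinning. All these seeds are mutation equivalent. A change of decoration is a sequence of mutations inside the triangle, and a flip is a sequence of mutations inside the quadrilateral. From now on $\cO_q$ and $\cO$ refer to this mutation class.

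We call such a triangulation \emph{adapted} if every interior edge has a puncture as an endpoint. For a once-punctured disk, we obtain one by joining the puncture to all special points. For two or more punctures, see Lemma \ref{annuli}. In an adapted triangulation, the triangles $\tau_1,\dots,\tau_m$ around $s\in S$ are distinct and $m\geq2$. We number them so that $\tau(s):=\tau_1$ contains the interval preceding $s$. The third corner of $\tau(s)$ is a puncture, so different $s$ give different $\tau(s)$.

A \emph{corner seed} at $s$ is one in which $\tau_1,\dots,\tau_m$ are all decorated with the corner $s$. Let $\bfj$ be the concatenation of $m$ copies of $\bfi$, and let $n_i$ be the number of letters $i$ in $\bfi$. The vertices inside these triangles and on the edges at $s$ form $r$ disjoint paths
\[
(i,0)\to(i,1)\to\dots\to(i,mn_i),\qquad i\in I.
\]
Each path crosses $\tau_1,\dots,\tau_m$ in turn, and $(i,a)$ lies on an edge exactly when $n_i$ divides $a$. If $j_l$ is the $a$-th letter $i$ of $\bfj$, put $t_l:=X^{e_{(i,0)}+\dots+e_{(i,a-1)}}$. These monomials satisfy \eqref{tcomm}. One defines
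\begin{equation}\label{WK}
\cW_{s,i}:=\sum_{j_l=i}t_l,\qquad\cK_{s,i}:=X^{e_{(i,0)}+\dots+e_{(i,mn_i)}}.
\end{equation}
At $v=1$, the coordinates are so constructed that
\begin{equation}\label{wilson}
u_s=x_{j_1}(t_1)\cdots x_{j_{mN}}(t_{mN}),\qquad\alpha_i(h_s)=\cK_{s,i}.
\end{equation}
Each frozen vertex $b$ is the starting vertex $(i,0)$ for exactly one pair $(s,i)$, and we also write $\cW_b$ for $\cW_{s,i}$.

\subsubsection{Known results}

\begin{thm}[Goncharov--Shen \cite{GS19}]\label{GS}
\begin{enumerate}
\item The elements $\cW_{s,i}$ and $\cK_{s,i}^{\pm1}$ lie in $\cO_q$. For $\bS=\odot_n$ with special points $s,s'$, there is a homomorphism $\kappa_n:\fD_q(\fg)\to\bK\cO_q$ sending $E_i,F_i,K_i,K_i'$ to $\cW_{s,i},\cW_{s',i^*},\cK_{s,i},\cK_{s',i^*}$ respectively.
\item The Donaldson--Thomas transformation of $\sP$ is a cluster transformation. Thus every seed is the end of a reddening sequence.
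\item The birational action of $W$ on the flag at a puncture quantizes to an $\bL$-linear action on $\cO_q$ that fixes all $\cW_{s,i}$ and $\cK_{s,i}$. This action is quasi-cluster: for each $w\in W$ and each seed $\Sigma$, there is a seed $\Sigma'$ such that $w$ maps the monomials of $\Sigma$ onto those of $\Sigma'$, and the mutable variables onto the mutable variables.
\end{enumerate}
\end{thm}

The small surfaces excluded in \cite{GS19} do not occur here, since $\bS$ has non-empty boundary and at least three marked points.

\begin{thm}[Shen {\cite[Theorem 1.1]{She20}}]\label{Shen}
The classical algebra $\cO$ equals the ring $\C[\sP]$ of regular functions.
\end{thm}

\begin{thm}[Ip--Ye {\cite[Theorem 4.9 and Section 4.3]{IY25}}]\label{IY}
The elements $\cW_{s,i}$ and $\cK_{s,i}$ lie in $\cO_q^\pol$.
\end{thm}

Their proof mutates along the $i$-th path, which turns both elements into standard monomials in the frozen variables, and then applies the sign coherence of $c$-vectors.

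\section{Universal polynomials}\label{sec:poly}

\subsection{Main results}

We first bound the degrees of a classical universal polynomial. Note that $\cW_b$ has exponent $1$ in $X_b$ and exponent $0$ in the other frozen variables.

\begin{lem}\label{lead}
At $v=1$, the coefficient of the monomial $X_b$ in $\cW_b$ is $1$ in every seed.
\end{lem}

\begin{proof}
This holds in a corner seed. Consider two seeds related by the mutation at $k$. Exchanging them if necessary, we may assume that $\ve_{kb}=-c\leq0$. By Lemma \ref{basic}(1) and Theorem \ref{IY}, the part of $\cW_b$ involving no mutable variable other than the $k$-th is $X_b\,p(X_k)=X_b'\,p'(X_k')$ for some polynomials $p,p'$. By \eqref{cmut},
\[
p(X_k)=(1+X_k)^c\,p'(X_k^{-1}).
\]
Hence $p'$ is constant, and $p(0)=p'(0)$.
\end{proof}

\begin{prop}\label{bound}
Let $f\in\cO^\pol$ be homogeneous with frozen exponents $(a_b)_{b\in V_\fr}$. Then for every seed and every mutable vertex $j$,
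\[
\deg_{X_j}f\leq\sum_{b\in V_\fr}a_b\deg_{X_j}\ov{\cW_b}.
\]
In particular, a cluster variable that occurs in no $\ov{\cW_b}$ occurs in no element of $\cO^\pol$.
\end{prop}

\begin{proof}
Choose a reddening sequence from some $\Sigma'$ to the given seed. Write $f=\prod_bX_b^{a_b}\sum_nf_nX^n$ with $n\in\N^{V_\uf}$, and put $c:=\sum_ba_bc_b$. By \eqref{red},
\begin{equation}\label{expand}
f=\prod_b(X_b')^{a_b}\sum_nf_n\,(X')^{c-n}\,(1+\text{higher terms}).
\end{equation}
Suppose that $n$ is maximal, for the componentwise order, among the exponents with $f_n\neq0$. Then the term with $(X')^{c-n}$ in \eqref{expand} cannot cancel. Since $f$ is a polynomial in $\Sigma'$, we get $n\leq c$. Hence all exponents $n$ of $f$ satisfy $n\leq c$.

Now apply \eqref{expand} to $\ov{\cW_b}$. The monomial $X_b'$ occurs in it by Lemma \ref{lead}, so some exponent $n$ of $\ov{\cW_b}$ satisfies $c_b-n\leq0$. Thus $(c_b)_j\leq\deg_{X_j}\ov{\cW_b}$. As $a_b\geq0$, the inequality follows.
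\end{proof}

Next we construct the candidate for $\cO_q^\pol$. By \eqref{WK}, the assignment $E_i\mapsto\cW_{s,i}$ defines a homomorphism $\iota_s:\cU^+\to\bK\cO_q^\pol$, which equals $\Phi_\bfj$ in a corner seed. Fix orders on $S$ and $S\times I$. For $a=(a_s)\in\cS^S$ and $\beta\in\Z^{S\times I}$, put
\[
\cK^\beta:=\prod_{s,i}\cK_{s,i}^{\beta_{s,i}},\qquad\xi_{a,\beta}:=\Big(\prod_s\iota_s(\xi_{a_s})\Big)\cK^\beta.
\]

\begin{defn}
Let $\bfD_\bS$ be the $\bL$-span of all $\xi_{a,\beta}$, and let $\bfD_\bS^\pol$ be the span of those with $\beta\geq0$.
\end{defn}

The frozen degree of $\xi_{a,\beta}$ is the sum of the entries of $a$ plus twice the sum of the entries of $\beta$. So $\bfD_\bS^\pol$ is graded, with pieces of finite rank.

Fix an adapted triangulation, and a seed $\Sigma_0$ for it in which each $\tau(s)$ is decorated with the corner $s$. The \emph{edge variables} are the variables of $\Sigma_0$ on interior edges, and the \emph{edge degree} is the total degree in them. We call an element \emph{edge-polynomial} if its expansion in $\Sigma_0$ contains no negative power of an edge variable.

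\begin{prop}\label{tri}
\begin{enumerate}
\item We have $\bfD_\bS\subset\cO_q$ and $\bfD_\bS^\pol\subset\cO_q^\pol$.
\item The $\xi_{a,\beta}$ are linearly independent, and $\bfD_\bS$ and $\bfD_\bS^\pol$ are saturated.
\item Pullback by $(\gamma_s)_{s\in S}$ identifies $\C[B^S]$ with $\ov{\bfD_\bS}$, and identifies the polynomial ring
\[
A:=\C[U^S][\alpha_i(h_s)]_{s\in S,\,i\in I}
\]
with $\ov{\bfD_\bS^\pol}$.
\item The edge-polynomial elements of $\bfD_\bS$ and of $\C[B^S]$ form $\bfD_\bS^\pol$ and $A$ respectively.
\end{enumerate}
\end{prop}

\begin{proof}
For $x\in\bfA$, the element $\iota_s(x)\in\bK\cO_q^\pol$ has coefficients in $\bL$ in a corner seed, by \eqref{feigin}. Lemma \ref{basic}(2) then gives (1).

We reach a corner seed at $s$ from $\Sigma_0$ by mutations inside $\tau_2,\dots,\tau_m$. These preserve the exponents of the edge variables. They also fix the $N$ variables that lie inside $\tau(s)$ or on its boundary side, because those vertices are not adjacent to the mutated ones. The monomials $t_1,\dots,t_N$ involve only these $N$ variables and have independent exponents. The $t_l$ with $l>N$ have positive edge degree. Hence in $\Sigma_0$,
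\[
\iota_s(x)=\Phi_\bfi(x)+(\text{terms of positive edge degree}),
\]
where $\Phi_\bfi(x)$ is written in the monomials $t_1,\dots,t_N$ belonging to $s$. Different $s$ use disjoint sets of variables.

The element $\cK_{s,i}$ is a monomial in $\Sigma_0$. Its exponents on the edge variables are $1$ on a non-empty set of vertices and $0$ elsewhere. These sets are disjoint for different $(s,i)$, since no interior edge joins two special points. Therefore the products $t^a\cK^\beta$, for $a\in(\N^N)^S$ and $\beta\in\Z^{S\times I}$, have distinct exponents, and $t^a\cK^\beta$ is edge-polynomial exactly when $\beta\geq0$.

Let $|\beta|$ be the edge degree of $\cK^\beta$, and let $a,a'\in\cS^S$. By \eqref{string}, the coefficient of $t^a\cK^\beta$ in $\xi_{a',\beta'}$ is a power of $v$ if $(a',\beta')=(a,\beta)$. It is zero for all other pairs with $|\beta'|\geq|\beta|$.

Now let $f=\sum c_{a,\beta}\,\xi_{a,\beta}$ be a non-trivial $\bK$-linear combination, and choose a non-zero term with $|\beta|$ minimal. The coefficient of $t^a\cK^\beta$ in $f$ is $c_{a,\beta}$ times a power of $v$. So $f\neq0$. If $f\in\T_{\Sigma_0}$, then $c_{a,\beta}\in\bL$, and if $f$ is edge-polynomial, then $\beta\geq0$. Subtracting this term and repeating, we obtain (2) and the quantum half of (4).

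By \eqref{feigin} and \eqref{wilson}, the $\ov{\xi_{a,\beta}}$ are the pullbacks of a basis of $\C[B^S]$, and those with $\beta\geq0$ come from a basis of $A$. The preceding argument at $v=1$ gives (3) and the rest of (4).
\end{proof}

Suppose now that $\bS$ has at least two punctures, and fix one of them, $p$. Join $p$ to each boundary circle $C$ by arcs that are disjoint away from $p$. Let $\ell_C$ be the loop at $p$ that follows the arc, goes around $C$ and returns. It cuts off an annulus $\bS_C$ with no puncture in its interior. Transporting the flag at $p$ across $\bS_C$ to a fixed pinning on $C$, we obtain a morphism
\[
\pi:\sP\longrightarrow Y:=B^S\times\prod_CG/B.
\]
A point of $Y$ is the same as a local system with flags and pinnings on each $\bS_C$, with no condition and no pinning on $\ell_C$.

\begin{lem}\label{annuli}
The surface $\bS$ has an adapted triangulation. The morphism $\pi$ is surjective, and $\pi^*\C(Y)$ is generated by a subset of the variables of some seed.
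\end{lem}

\begin{proof}
Let $\bS'$ be the complement of the annuli. It is connected and contains the other punctures. Given a point of $Y$, fill in $p$ and glue the local systems on the annuli at $p$, using isomorphisms of the fibers that match the flags. Since $\bS'$ has a puncture, it retracts onto a graph containing its boundary, so the local system extends over $\bS'$. The monodromy at $p$ is trivial, so the flag at $p$ is invariant. At the other punctures we choose any invariant flags. This proves surjectivity.

If $C$ has $k$ special points, triangulate $\bS_C$ by $k+1$ edges from $p$ to the special points. Call the coordinates of these $k+1$ triangles, except those on $\ell_C$, the \emph{annular coordinates}. They belong to $\pi^*\C(Y)$, and their number is
\[
(k+1)(N-r)+(k+1)r+kr=\dim(B^k\times G/B).
\]

We claim that the annular coordinates of all the circles $C$ belong to one seed. If $\bS'$ is not a once-punctured monogon, it can be triangulated without self-folded triangles \cite[Lemma 2.13]{FST08}. This gives an adapted triangulation of $\bS$ and proves the claim.

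Otherwise $\bS$ is a twice-punctured disk, and $\bS'$ is a triangle folded along an edge $e$ joining the punctures. Flipping $\ell_C$ gives an adapted triangulation. Apply to its seed the mutations that undo this flip on the surface cut along $e$. None of them is at a vertex of $e$. The rules for mutating the variables off $e$, and the arrows between them, do not involve the vertices of $e$. So these variables change exactly as on the cut surface, and the resulting seed contains the annular coordinates.

The field generated by the annular coordinates thus has transcendence degree $\dim Y$, so $\pi^*\C(Y)$ is algebraic over it. Being generated by part of a seed, it is algebraically closed in $\C(\sP)$. Hence it equals $\pi^*\C(Y)$.
\end{proof}

We can now state the main theorem. For $w\in W$, with $l$ the length function and $s_i$ the simple reflections, put
\[
\rho_w:=\sum_{i:\ l(ws_i)<l(w)}\omega_i,\qquad\mu_w:=w\rho_w.
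\]

\begin{thm}\label{main}
Let $\fg$ be any semisimple Lie algebra, and let $\bS$ be as in Section \ref{sec:real}.
\begin{enumerate}
\item If $\bS$ has at least two punctures, then $\cO_q^\pol=\bfD_\bS^\pol$.
\item If $\bS$ is a once-punctured disk, then
\begin{align*}
\cO_q^\pol&=\bigoplus_{w\in W}\bfD_\bS^\pol\,\bfZ_{\mu_w},&(\cO_q^\pol)^W&=\bfD_\bS^\pol,\\
\cO_q&=\bigoplus_{w\in W}\bfD_\bS\,\bfZ_{\mu_w},&\cO_q^W&=\bfD_\bS,
\end{align*}
where the $\bfZ_\mu$ are the monomials of Definition \ref{defZ}. An element $f\in\cO_q$ is universally polynomial if and only if $w(f)$ is edge-polynomial for every $w\in W$.
\end{enumerate}
\end{thm}

\begin{proof}
We prove (1) here and (2) in Section \ref{sec:disk}.

Let $f\in\cO^\pol$. Each $\ov{\cW_b}$ is a function of some $u_s$, so it lies in $\pi^*\C(Y)$. Applying Proposition \ref{bound} in the seed of Lemma \ref{annuli}, we find that $f=\pi^*F$ for a rational function $F$ on $Y$.

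Suppose that $F$ has a polar divisor. Since $Y$ is smooth, there is then a point $y\in Y$ at which $1/F$ is regular and vanishes. As $\pi$ is surjective, we can choose a point of $\sP$ over $y$. Near that point $f\cdot\pi^*(1/F)=1$, which is impossible because $f$ is regular by Theorem \ref{Shen}. So $F$ is regular on $Y$.

Since $G/B$ is connected and projective, $f\in\C[B^S]$. As $f$ is edge-polynomial, Proposition \ref{tri}(4) gives $f\in A$. We have shown that
\[
\ov{\cO_q^\pol}\subset\cO^\pol\subset A=\ov{\bfD_\bS^\pol}.
\]
Lemma \ref{lift}, applied to $\bfD_\bS^\pol\subset\cO_q^\pol$, gives (1).
\end{proof}

\begin{eg}
Let $\fg=\mathfrak{sl}_2$ and $\bS=\odot_1$. The quiver is $1\to2\to3\to4\to1$ with $1,3$ frozen, and $\kappa_1$ is given by
\[
F\mapsto X_1+X^{e_1+e_2},\quad E\mapsto X_3+X^{e_3+e_4},\quad K'\mapsto X^{e_1+e_2+e_3},\quad K\mapsto X^{e_1+e_3+e_4}.
\]
Proposition \ref{bound} gives the inequalities $n_2\leq n_1$ and $n_4\leq n_3$ found in \cite[Example 4.6]{IY25}. The two monomials $\bfZ_{\pm\omega_1}$ are $X^{e_1+e_3}$ and $X^{e_1+e_2+e_3+e_4}$. Their sum is the Casimir element and their product is $\kappa_1(KK')$. Together with the four elements above, they are the six generators listed in that example.
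\end{eg}

\subsection{The once-punctured disk}\label{sec:disk}

Let $\bS$ be a once-punctured disk with special points $1,\dots,k$. Then
\[
\sP=\{(\gamma_1,\dots,\gamma_k,\mathsf B)\in B^k\times G/B:\ g\in\mathsf B\},\qquad g:=\gamma_1\ov w_0\cdots\gamma_k\ov w_0,
\]
where flags are viewed as Borel subgroups.

\begin{lem}\label{Wpol}
The action of $W$ preserves $\cO_q^\pol$ and the frozen degree.
\end{lem}

\begin{proof}
Let $w,\Sigma,\Sigma'$ be as in Theorem \ref{GS}(3). By Lemma \ref{lead}, in every seed $\ov{\cW_b}$ is $X_b$ times a polynomial in the mutable variables with constant term $1$. Comparing the lowest terms of $w(\ov{\cW_b})=\ov{\cW_b}$ in $\Sigma'$ gives $w(X_b)=X_b'$. So $w$ maps the variables of $\Sigma$ onto those of $\Sigma'$ and preserves the frozen degree. If $f$ is a polynomial in $\Sigma'$, then $w^{-1}(f)$ is a polynomial in $\Sigma$. Since $\Sigma$ is arbitrary, the lemma follows.
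\end{proof}

We need the toric ring underlying Vinberg's semigroup \cite{Vin95}. Let $R\subset\Z[P\times P]$ be spanned by the $z^\nu e^\mu$ with $\nu-\mu^+\in Q_+$. This condition says that $\nu-w\mu\in Q_+$ for all $w\in W$. It defines the lattice points of a rational polyhedral cone, so $R$ and $R\otimes\C$ are normal. Let $L_i$ be the $i$-th fundamental representation, and put
\[
y_\mu:=z^{\mu^+}e^\mu,\qquad\chi_i:=z^{\omega_i}\,\mathrm{ch}\,L_i,\qquad R_0:=\Z[z^{\alpha_i},\chi_i]_{i\in I}\subset R.
\]
The next lemma is a form of the descent basis theorem of Steinberg \cite{Ste75} and Garsia--Stanton \cite{GaSt84}. We include its proof.

\begin{lem}\label{toric}
The ring $R_0$ is a polynomial ring in the $2r$ given generators, and $\{y_{\mu_w}\}_{w\in W}$ is a basis of $R$ over $R_0$. The determinant
\[
\delta:=\det\big(e^{w'\mu_w-\mu_w}\big)_{w',w\in W}\in\Z[Q]
\]
is non-zero modulo every prime number.
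\end{lem}

\begin{proof}
The ring $R$ is positively graded by the height of $\nu$, and the $y_\mu$ form a basis of it over $\Z[z^{\alpha_i}]_{i\in I}$. For dominant $\lambda=\sum_im_i\omega_i$, put $\chi^\lambda:=\prod_i\chi_i^{m_i}$. It suffices to show that the $\chi^\lambda y_{\mu_w}$ form a $\Z$-basis of $R/(z^{\alpha_i})_{i\in I}$.

In this quotient, $y_\mu y_{\mu'}=y_{\mu+\mu'}$ if $\mu$ and $\mu'$ lie in a common closed Weyl chamber, and $y_\mu y_{\mu'}=0$ otherwise. Also $\chi_i=\sum_{\mu\in W\omega_i}y_\mu$. Hence $\chi^\lambda y_{\mu_w}$ is the sum of the $y_\mu$ over the distinct weights $\mu=w'(\lambda+\rho_w)$ with $w'\in w\,\mathrm{Stab}(\rho_w)$.

Every weight $\mu$ is uniquely of the form $w(\lambda+\rho_w)$ with $\lambda$ dominant, where $w$ is the shortest element taking $\mu^+$ to $\mu$. Call $l(w)$ the length of $\mu$. Since $w$ is the unique shortest element of $w\,\mathrm{Stab}(\rho_w)$, the sum above is $y_{w(\lambda+\rho_w)}$ plus terms of greater length in the same orbit. This unitriangularity proves the first assertion.

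Setting $z=1$, we see that the $e^{\mu_w}$ span $\Z[P]$ over $\Z[P]^W$. For a prime $p$, they therefore form a basis of the Galois extension $\mathbb F_p(P)/\mathbb F_p(P)^W$, which has degree $|W|$. By Dedekind's independence of characters, $\det(e^{w'\mu_w})\neq0$ modulo $p$.
\end{proof}

Let $\wh G\supset\wh B\supset\wh H$ be the simply connected cover with its Borel subgroup and torus. Define $\wh\sP$ like $\sP$, using $\wh\gamma_s=u_s\wh h_s\in\wh B$ and $\wh g=\wh\gamma_1\ov w_0\cdots\wh\gamma_k\ov w_0$. Then $\sP$ is the quotient of $\wh\sP$ by $k$ copies of the center of $\wh G$. Let $\Lambda:\wh\sP\to\wh H$ be the class of $\wh g$ in $\mathsf B/[\mathsf B,\mathsf B]$.

Over the regular elements of $\wh G$, the Grothendieck--Springer variety $\{(g,\mathsf B):g\in\mathsf B\}$ is the fiber product with $\wh H$ over $\wh H/W$. The non-regular elements have codimension at least two \cite{Ste65,Slo80}. So its ring of functions is $\C[\wh G]\otimes_{\C[P]^W}\C[P]$, with $W$ acting on the second factor. The map $\wh g:\wh B^k\to\wh G$ is smooth, since $k\geq2$ and $\wh B\ov w_0\wh B$ is open. Flat base change gives
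\begin{equation}\label{springer}
\C[\wh\sP]=\C[\wh B^k]\otimes_{\C[P]^W}\C[P].
\end{equation}

Define a ring homomorphism
\[
\phi:R\to\C[\wh\sP],\qquad z^\nu e^\mu\mapsto\nu^*(\wh h_1\cdots\wh h_k)\,\mu(\Lambda),
\]
and put $Z_\mu:=\phi(y_\mu)$. Since $\nu^*+\mu\in Q$, the image of $\phi$ is invariant under the $k$ copies of the center, so it lies in $\C[\sP]$. Each $Z_\mu$ is a unit, and $w(Z_\mu)=Z_{w\mu}$. Taking invariants in \eqref{springer}, we obtain
\begin{equation}\label{classical}
\C[\sP]=\bigoplus_{w\in W}\C[B^k]\,Z_{\mu_w},\qquad\C[\sP]^W=\C[B^k].
\end{equation}

\begin{prop}\label{closure}
The integral closure of $A$ in $\C[\sP]$ is $\bigoplus_wAZ_{\mu_w}$, and it contains every $Z_\mu$.
\end{prop}

\begin{proof}
The operator $\omega_i^*(\wh h_s)\,\wh h_s$ acts on the weight space $\mu$ of $L_i$ by $(\mu-w_0\omega_i)(h_s)$. This is a monomial in the $\cK_{s,j}$ with non-negative exponents, and it equals $1$ only for the lowest weight. Hence
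\[
\phi(\chi_i)=\omega_i^*(\wh h_1\cdots\wh h_k)\,\tr_{L_i}(\wh g)\in A.
\]
Also $\phi(z^{\alpha_i})=\prod_s\cK_{s,i^*}\in A$. By Lemma \ref{toric}, $\bigoplus_wAZ_{\mu_w}=A\,\phi(R)$. This is a ring, it is finite over $A$, and it contains every $Z_\mu$.

Conversely, let $f=\sum_wa_wZ_{\mu_w}$, with $a_w\in\C[B^k]$, be integral over $A$. We must show that no $a_w$ contains a negative power of any $\cK_{s,i}$. By cyclic symmetry it is enough to treat $s=1$.

Let $Y_1:=U\times\C^r\times\wh B^{k-1}$, with coordinates $u_1$, $(\cK_{1,i})_i$ and $\wh\gamma_2,\dots,\wh\gamma_k$, so that $A\subset\C[Y_1]$. Define
\[
\psi:R\to\C[\wh\sP],\qquad z^\nu e^\mu\mapsto\nu^*(\wh h_1)\,\mu(\Lambda).
\]
It differs from $\phi$ by the units $\nu^*(\wh h_2\cdots\wh h_k)$ of $\C[Y_1]$. Hence $\psi(R_0)\subset\C[Y_1]$, and
\begin{equation}\label{basechange}
\bigoplus_w\C[Y_1]\,Z_{\mu_w}\simeq\C[Y_1]\otimes_{R_0,\psi}R.
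\end{equation}

We claim that the morphism $Y_1\to\C^{2r}$ given by $\psi|_{R_0}$ is smooth at some point $y$ where all $\cK_{1,i}$ vanish. Its first $r$ components are the coordinates $\psi(z^{\alpha_i})=\cK_{1,i^*}$. On their common zero locus, the other components are
\[
\psi(\chi_i)=\tr_{L_i}\big(u_1\,\Pi_i\,\ov w_0\,\wh\gamma_2\ov w_0\cdots\wh\gamma_k\ov w_0\big),
\]
where $\Pi_i$ is the projection to the lowest weight line. The $U$-orbit of this line spans $L_i$, so we can choose $y$ in this locus at which all $r$ traces are non-zero. Replacing $\wh\gamma_2$ by $h\wh\gamma_2$, for $h\in\wh H$, multiplies the $i$-th trace by $\omega_i(h)$, because $\Pi_i\ov w_0h=\omega_i(h)\Pi_i\ov w_0$. So the differential at $y$ is surjective, which proves the claim.

Normality is preserved by smooth base change. Hence the ring \eqref{basechange} is normal over an affine neighborhood of $y$, and so it contains the integral element $f$ there. Thus each $a_w$ is regular at $y$, and cannot contain a negative power of any $\cK_{1,i}$.
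\end{proof}

\begin{defn}\label{defZ}
By Lemma \ref{basic}(3), the unit $Z_\mu$ is a scalar multiple of a monomial $X^{n(\mu)}$ of $\Sigma_0$. We let $\bfZ_\mu$ be the quantum monomial $X^{n(\mu)}$.
\end{defn}

The ring of polynomials in any seed contains $A$ and is integrally closed. So $Z_\mu\in\cO^\pol$ by Proposition \ref{closure}, and $\bfZ_\mu\in\cO_q^\pol$ by Lemma \ref{basic}(3).

\begin{lem}\label{sat}
The sum $M':=\sum_w\bfD_\bS^\pol\,\bfZ_{\mu_w}$ is direct and saturated.
\end{lem}

\begin{proof}
By Theorem \ref{GS}(3) and Lemma \ref{basic}(3), $w(\bfZ_\mu)$ is a monomial in $\Sigma_0$. Its exponent can be read at $v=1$, so $w(\bfZ_\mu)=\bfZ_{w\mu}$. Since $\bfZ_\mu$ commutes with the mutable variables,
\[
\bfZ_\mu\cW_b=q^{-2\{n(\mu),e_b\}}\cW_b\bfZ_\mu.
\]
Applying $w$ shows that $n(w\mu)-n(\mu)$ pairs trivially with each frozen $e_b$, and hence with all of $\Z^V$.

This difference is the exponent of the unit $(w\mu-\mu)(\Lambda)$, and the weights $w\mu-\mu$ generate $Q$. Let $\zeta^\alpha$ be the quantum monomial with the exponent of $\alpha(\Lambda)$, for $\alpha\in Q$. Since $\Lambda$ is dominant, $e^\alpha\mapsto\zeta^\alpha$ embeds $\Z[Q]$ in the center of $\T_{\Sigma_0}$. We have $\bfZ_{w\mu}=\bfZ_\mu\zeta^{w\mu-\mu}$.

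Let $f=\sum_wf_w\bfZ_{\mu_w}$ lie in $\T_{\Sigma_0}$, with $f_w\in\bK\bfD_\bS^\pol$. Then $f\in\cO_q$ by Lemma \ref{basic}(2). As $W$ fixes the $f_w$,
\[
w'(f)=\sum_wf_w\bfZ_{\mu_w}\zeta^{w'\mu_w-\mu_w}\in\T_{\Sigma_0}\qquad(w'\in W).
\]
By Cramer's rule, $\delta f_w$ lies in $\T_{\Sigma_0}$, and it is zero if $f=0$. So the sum is direct.

Let $\varpi$ be a prime element of the factorial ring $\bL$. Then $\T_{\Sigma_0}/\varpi\T_{\Sigma_0}$ is a domain. The image of $\delta$ in it is non-zero, because the coefficients of $\delta$ are coprime integers by Lemma \ref{toric}. So $\varpi$ cannot divide the least common denominator of the coefficients of $f_w$. Thus $f_w\in\T_{\Sigma_0}$, and $f_w\in\bfD_\bS^\pol$ by Proposition \ref{tri}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Let $M$ be the set of $f\in\cO_q$ such that $w(f)$ is edge-polynomial for all $w\in W$. It is saturated by Lemma \ref{basic}(2). By Lemma \ref{Wpol}, it is graded and
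\[
M'\subset\cO_q^\pol\subset M.
\]

Let $f\in M$. The coefficients of $\prod_w(T-w(\ov f))$ are $W$-invariant and edge-polynomial. By \eqref{classical} and Proposition \ref{tri}(4), they lie in $A$. So $\ov f$ is integral over $A$, and $\ov f\in\ov{M'}$ by Proposition \ref{closure}. Lemmas \ref{lift} and \ref{sat} now give $M'=\cO_q^\pol=M$.

If $f\in M^W$, then $\ov f$ itself lies in $A$. Lemma \ref{lift}, applied to $\bfD_\bS^\pol\subset M^W$, gives $M^W=\bfD_\bS^\pol$.

Finally, the element $\Omega:=\prod_{s,i}\cK_{s,i}$ is $W$-invariant and has exponent $1$ in every edge variable. So every $f\in\cO_q$ satisfies $f\Omega^m\in M$ for large $m$. Since $\Omega$ commutes with the $\bfZ_\mu$ up to powers of $v$, and $\bfD_\bS=\bigcup_m\bfD_\bS^\pol\Omega^{-m}$, the descriptions of $\cO_q$ and $\cO_q^W$ follow.
\end{proof}

\subsection{Consequences for quantum groups}

\begin{cor}\label{cor:qg}
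The Main Theorem holds. In particular, for every semisimple $\fg$, the map $\kappa_1$ induces an isomorphism
\[
\bfD/\langle K_iK_i'-1\rangle_{i\in I}\;\simeq\;\cO_q(\sP_{G,\odot_1})^W/\langle\cK_{s,i}\cK_{s',i^*}-1\rangle_{i\in I},
\]
whose left side is an $\bL$-form of $\cU_q(\fg)$.
\end{cor}

\begin{proof}
The lattice $\bfA$ is stable under $E_i\mapsto E_{i^*}$. So by Theorem \ref{GS}(1), $\kappa_n$ maps an $\bL$-spanning family of $\bfD$ to the family $\xi_{a,\beta}$, with $\bfD^\pol$ corresponding to $\beta\geq0$. By Proposition \ref{tri}(2), it identifies $\bfD$ with $\bfD_{\odot_n}$ and $\bfD^\pol$ with $\bfD_{\odot_n}^\pol$. Now apply Theorem \ref{main}.
\end{proof}

Suppose now that $\fg$ is simply laced. The seeds are then skew-symmetric and admit reddening sequences. By Davison--Mandel \cite{DM21}, $\cO_q$ has an $\bL$-basis $\Theta$ of theta functions, which contains the standard monomials of all seeds and is permuted by cluster automorphisms. Its structure constants, and the coefficients of its elements in every seed, lie in $\N[v^{\pm1}]$.

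\begin{cor}\label{cor:pos}
Let $\fg$ be simply laced. In both cases of Theorem \ref{main}, $\Theta\cap\cO_q^\pol$ is an $\bL$-basis of $\cO_q^\pol$. Consequently, for each $n\geq1$, the algebra $\bfD^\pol$ has a basis containing $E_i,F_i,K_i,K_i'$ all of whose elements are sent by $\kappa_n$ to polynomials with coefficients in $\N[v^{\pm1}]$ in every cluster.
\end{cor}

\begin{proof}
By Theorem \ref{main}, $\bK\cO_q^\pol$ is spanned by products of the $\cW_{s,i}$, the $\cK_{s,i}$ and, in case (2), the $\bfZ_\mu$. Each factor is a standard monomial in some seed, so each product is a non-negative combination of theta functions. No cancellation can occur among their expansions, so every theta function that appears is universally polynomial. This proves the first assertion. For $n\geq2$ the second follows at once. For $n=1$, take the sums over $W$-orbits, as in \cite{She22}.
\end{proof}

\section{Further questions}\label{sec:disc}

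Ip and Ye asked whether $\cO_q$ is generated by standard monomials \cite[Remark 4.7]{IY25}. Theorem \ref{main} shows that this is so for once-punctured disks, after extending scalars to $\bK$.

Three cases are not treated here. First, \cite{IY25} also proves polynomiality for the parabolic and zero Casimir realizations, and we have not determined the universal polynomials there. The proof of Proposition \ref{bound} may help, as it uses only reddening sequences and, for each frozen vertex $b$, a universal polynomial with lowest term $X_b$. Second, we have left out unpunctured surfaces, once-punctured surfaces other than disks, and boundary circles with a single special point. Third, specialization gives no information on the signs of quantum coefficients, and we do not know whether Corollary \ref{cor:pos} extends to the non-simply laced types.

\end{document}
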